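\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lem*}{Lemma}
\newtheorem*{cor*}{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Fl}{\operatorname{Fl}}

\begin{document}

\title[Ambient tractors and linearisation]{Ambient Tractors, Linearisation of
Conformal Maps, and Hilbert's Fourteenth Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
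We study fixed points of conformal transformations by viewing tractors as
homogeneous tensors on the Fefferman--Graham ambient space. In every signature,
a conformal map or vector field is linearisable around a fixed point unless the
conformal curvature vanishes there to infinite order. Hence on a real analytic
manifold it is linearisable or the manifold is conformally flat. The smooth
statement is sharp, and the analytic one fails for pairs of commuting vector
fields. The construction behind the last fact also gives a ten--dimensional
representation of $\Ga^2$ whose ring of invariants is not finitely generated.
\end{abstract}

\maketitle

\section{Introduction}\label{1}

A homothety which fixes a point is linear in normal coordinates around that
point. For conformal maps this is false, as the special conformal
transformations show, but one expects the failure to be tied to conformal
flatness. For vector fields in Riemannian signature this was proved by
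C.~Frances \cite{Fr}. Frances and K.~Melnick \cite{FM} showed that on a
connected real analytic Lorentzian manifold, a conformal vector field is
linearisable around each of its zeros unless the manifold is conformally flat.
This was recently refined for closed manifolds in \cite{DFMPZ}. In higher
signature, the results of \cite{FM} need hypotheses on the derivative of the
flow at the zero. Zeros at which this derivative is trivial are also studied in
\cite{MN,KT}, and zero sets are described in \cite{De}. To our knowledge it has
remained open whether the alternative ``linearisable or flat'' holds in general.
So has the weaker question, which goes back to \cite{Fr,FM}, whether an analytic
conformal vector field is always locally conjugate to a M\"obius field.

Our tool comes from a different part of conformal geometry. A.~\v Cap and
A.R.~Gover \cite{CG} identified the standard tractor bundle with the tangent
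bundle of the ambient space of \cite{FG} along the cone of metrics. Weighted
tractors become homogeneous ambient tensors, and the tractor $D$--operator
becomes a substitute for the ambient covariant derivative. In \cite{CG} this is
used to compute conformal invariants. We use it through Euler's identity: a
tensor of negative weight can be recovered from its derivatives of arbitrarily
high order by contracting with the Euler field. At a fixed point all these
derivatives are invariant, and this turns out to be very restrictive.

In section \ref{2} we answer both questions affirmatively, in all dimensions
$n\geq3$ and all signatures, for single conformal maps as well as for vector
fields. Theorem \ref{2.4} says that such a symmetry is a homothety of a local
metric in the conformal class unless the curvature vanishes to infinite order at
the fixed point. In definite and Lorentzian signature we prove the same for the
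whole isotropy group.

Section \ref{3} shows that this is optimal in two respects. For smooth
structures of indefinite signature, a non--linearisable field does not force
flatness on any open set. For analytic structures of high signature, two
commuting fields need not be simultaneously linearisable. (In CR geometry, a
non--linearisable isotropy group was found by V.V.~Ezhov \cite{Ez}.)

The difference between one and two fields has a consequence in invariant theory.
In characteristic zero, linear representations of the additive group $\Ga$ have
finitely generated rings of invariants \cite{We}. M.~Nagata \cite{Na} showed that
this fails for $\Ga^{13}$ and S.~Mukai \cite{Mu} that it fails for $\Ga^3$, while
G.~Freudenburg \cite{Fre} found a unipotent counterexample in dimension eleven.
The case of $\Ga^2$ is left open in \cite{Mu,To}, and we know of no later
solution. Theorem \ref{3.3} settles it with a counterexample in dimension ten.
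It is obtained by constructing a sequence of invariants which satisfies the same
Euler identity as the derivatives of a homogeneous tensor.

\section{Tractors at a fixed point}\label{2}

\subsection{Tractors as ambient tensors}\label{2.1}
Let $(M,c)$ be a smooth conformal manifold of signature $(p,q)$, with
$n=p+q\geq3$, and let $\cQ\to M$ be the ray bundle of metrics in $c$. By
\cite{FG} there is an ambient metric $h$ of signature $(p+1,q+1)$ on a manifold
$\tilde M\supset\cQ$ such that the tangential components of its Ricci curvature
vanish along $\cQ$. We write $\nabla$, $R$ and $\Delta$ for its connection,
curvature and Laplacian, and $X$ for the Euler field, which generates the
dilations. We need the following facts from \cite[2.4--2.6 and 3.2]{CG}.

\smallskip\noindent
(a) The bundle $\cT=(T\tilde M|_\cQ)/\R_+$, with the metric and connection induced
by $h$ and $\nabla$, is the normal standard tractor bundle. Ambient tensors $T$
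along $\cQ$ of conformal weight $w$ are sections of $\otimes^r\cT[w]$, and they
satisfy $\nabla_XT=wT$. Along $\cQ$, the field $X$ is a section of $\cT[1]$ which
spans the distinguished null line $\cT^1\subset\cT$, and $X^\perp=T\cQ$.

\smallskip\noindent
(b) On vectors tangent to $\cQ$, the two--form $R$ is the tractor curvature
$\Omega$. The tensor $K_{ABCDE}=X_{[A}R_{BC]DE}$ along $\cQ$ has weight $-1$ and
is determined by $\Omega$.

\smallskip\noindent
(c) On tensors of weight $w$, the operator $D_A=(n+2w-2)\nabla_A-X_A\Delta$ acts
tangentially along $\cQ$ and lowers the weight by one. It is the tractor
$D$--operator, so it depends only on $c$.

\smallskip
If $h(X,Y)=1$ and $\xi,\eta$ are tangent to $\cQ$, then inserting $Y,\xi,\eta$
into $3K$ gives $R(\xi,\eta)$. Thus $K$ also determines $\Omega$ algebraically.
The components of $\Omega$ are the Weyl and Cotton tensors. We call $c$
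\emph{infinitely flat} at $x$ if $\Omega$ vanishes to infinite order at $x$. If
$c$ is real analytic and $M$ is connected, this implies that $c$ is locally
conformally flat.

Since $X^\perp=T\cQ$, part (c) shows that for $\xi$ tangent to $\cQ$ we have
\begin{equation}\label{tang}
\xi^AD_AT=(n+2w-2)\nabla_\xi T .
\end{equation}
We apply this to the tensors
$$
T_k:=D^k(K^{\otimes n})\in\Gamma(\otimes^{5n+k}\cT[-n-k]),\qquad k\geq0 .
$$
For $w=-n-k$, neither $w$ nor $n+2w-2$ is zero. Putting $\xi=X$ and writing
$\iota_X$ for contraction of $X$ into the first index, we get
\begin{equation}\label{euler}
\iota_XT_{k+1}=(n+k)(n+2k+2)\,T_k .
\end{equation}

\subsection*{Remark}
In odd dimensions one could work with the ambient tensors $\nabla^kR$ instead. In
even dimensions these are determined by $c$ only below a critical order, where
the factor $n+2w-2$ vanishes, see \cite[3.3 and 3.4]{CG}. Passing to
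$K^{\otimes n}$ lets us start beyond the critical weight.

\subsection{The holonomy of a fixed point}\label{2.2}
Fix $x\in M$, and let $\Conf_x$ be the group of germs at $x$ of conformal
diffeomorphisms which fix $x$. A conformal vector field vanishing at $x$
generates a one--parameter subgroup of $\Conf_x$. Each $f\in\Conf_x$ lifts
canonically to $\cT$, preserving the metric, the connection and $X$, and hence
also all $T_k$. Its action on $\cT_x$ is called the \emph{holonomy} $F_f$, and
$f\mapsto F_f$ is a homomorphism to $O(\cT_x)$. We trivialise the density bundles
at $x$ and write $X$ also for the vector $X(x)\in\cT_x$. Then every $F_f$
multiplies $X$ and each of the tensors $T_k(x)$ by a scalar.

For a subgroup $\Gamma\subset\Conf_x$, let $H$ be the Zariski closure of
$\{F_f:f\in\Gamma\}$, and let $\fu$ be the Lie algebra of the unipotent radical of
$H$. The subspaces $\R X$ and $\R T_k(x)$ are invariant under $H$, so
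\begin{equation}\label{kill}
NX=0\quad\text{and}\quad N\cdot T_k(x)=0\qquad\text{for all $N\in\fu$ and $k\geq0$.}
\end{equation}
Let $\fu\cT_x$ denote the span of the images of all $N\in\fu$. The next result is
essentially known for a single vector field, see \cite{Ca,Fr}. Its proof uses the
normal coordinates of the Cartan connection, compare \cite[5.1]{CS}.

\begin{prop*}
Suppose that $X\notin\fu\cT_x$. Then there are a chart centred at $x$ and a metric
$g\in c$ defined near $x$ such that every $f\in\Gamma$ is linear in the chart and
is a homothety of $g$. The same holds for any vector field whose flow lies in
$\Gamma$. If $c$ is real analytic, then so are the chart and $g$.
\end{prop*}

\begin{proof}
The subspace $(\fu\cT_x)^\perp$ consists of the vectors killed by $\fu$. The group
$H$ acts on it through a reductive quotient, and hence completely reducibly. By
assumption, its intersection with $X^\perp$ is an invariant hyperplane. Let
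$\R I$ be an invariant complement, with $h(I,X)=1$. If $F\in H$ and $FX=\mu X$,
then $FI=\mu^{-1}I$. If $h(I,I)\neq0$, this forces $\mu=\mu^{-1}$. So in any case,
the null vector $Y=I-\frac12h(I,I)X$ is a common eigenvector of $H$, and
$h(X,Y)=1$.

Let $\V=\R^{p+1,q+1}$, and let $e_0,e_\infty\in\V$ be null vectors with inner
product $1$. Let $P\subset O(\V)$ be the stabiliser of $\R e_0$, let $G_0\subset P$
be the stabiliser of $\R e_\infty$, and let
$\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ be the associated grading
of $\so(\V)$. The Cartan bundle $\pi:\cG\to M$ consists of the isometries
$\V\to\cT_y$ which map $e_0$ into $\cT^1_y$, see \cite[2.2]{CG}. Each $f$ lifts to
an automorphism $\hat f$ of $\cG$ which preserves the Cartan connection $\omega$.

Choose $u\in\cG_x$ with $u(e_0)=X$ and $u(e_\infty)=Y$. For $f\in\Gamma$ we then
have $\hat f(u)=u\cdot b$ with $b\in G_0$. For small $Z\in\mathfrak g_{-1}$ put
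$\sigma(Z)=\Fl_1^{\omega^{-1}(Z)}(u)$. Then $\varphi=\pi\circ\sigma$ is the inverse
of a chart. Since $\hat f$ preserves $\omega$ and $\omega$ is equivariant,
\begin{equation}\label{lin}
\hat f(\sigma(Z))=\Fl_1^{\omega^{-1}(Z)}(u\cdot b)=\sigma(\Ad(b)Z)\cdot b .
\end{equation}
Thus $f\circ\varphi=\varphi\circ\Ad(b)$. Next, $\varphi(Z)\mapsto\sigma(Z)(e_0)$ is
a nowhere vanishing section of $\cT^1$, that is, a density of weight $-1$, so it
determines a metric $g\in c$. By \eqref{lin}, $f$ multiplies this section by a
constant, so $f$ is a homothety of $g$. For the flow of a vector field,
\eqref{lin} holds on a fixed neighbourhood for all small times, and we may
differentiate it. Finally, $\cG$, $\omega$ and $\sigma$ are analytic if $c$ is.
\end{proof}

\subsection{The weight argument}\label{2.3}
We now show that the opposite situation forces flatness, provided that it is
caused by a single element of $\fu$.

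\begin{prop*}
If $X\in N\cT_x$ for some $N\in\fu$, then $c$ is infinitely flat at $x$.
\end{prop*}

\begin{proof}
The map $N$ is nilpotent and nonzero. By the Jacobson--Morozov theorem it is the
raising operator of an $\mathfrak{sl}_2$--triple in $\so(\cT_x)$. For a finite
dimensional representation $W$ of this triple, let $W_{\geq j}$ be the sum of the
weight spaces of weight at least $j$. The kernel of $N$ on $W$ is spanned by
highest weight vectors, and the trivial summands do not meet the image of $N$.
Hence
$$
\ker N\subset W_{\geq0},\qquad \ker N\cap NW\subset W_{\geq1}.
$$
By \eqref{kill}, all weights occurring in any $T_k(x)$ are therefore $\geq0$, and
all weights occurring in $X$ are $\geq1$. Contraction is equivariant, so
$\iota_X$ raises weights by at least one. By \eqref{euler}, $T_k(x)$ is a multiple
of $(\iota_X)^jT_{k+j}(x)$. It thus lies in $(\otimes^{5n+k}\cT_x)_{\geq j}$ for
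every $j$, and so $T_k(x)=0$ for all $k$.

Suppose inductively that all $T_k$ vanish to order $\ell\geq1$ at $x$. Choose a
metric in $c$, and thereby view $M$ as a submanifold of $\cQ$ and the $T_k$ as
sections of tensor powers of $\cT$. By \eqref{tang}, the covariant derivative of
$T_k$ is a nonzero multiple of a component of $T_{k+1}$, so it vanishes to order
$\ell$. Hence $T_k$ vanishes to order $\ell+1$.

In particular, $K^{\otimes n}$ vanishes to infinite order at $x$. Then so does the
$n$th power of each component of $K$, and hence $K$ and $\Omega$ do as well.
\end{proof}

\subsection{The linearisation theorem}\label{2.4}
Suppose that $\Gamma$ is generated by one germ $f$, with Jordan decomposition
$F_f=F_sF_u$. Then $H$ is commutative and $\fu$ is spanned by $\log F_u$.
Similarly, if $\Gamma$ is a flow with holonomies $\exp(tA)$, then $\fu$ is spanned
by the nilpotent part of $A$. In both cases $\fu\cT_x$ is the image of a single
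element of $\fu$, so one of Propositions \ref{2.2} and \ref{2.3} applies. This
proves our main result.

\begin{thm*}
Let $(M,c)$ be a smooth conformal manifold of dimension $n\geq3$ and any
signature, and let $x\in M$. Consider a local conformal diffeomorphism which
fixes $x$, or a local conformal vector field which vanishes at $x$. Then at least
one of the following holds.

\noindent
(1) Near $x$, it is linear in a suitable chart and is a homothety of some metric
in $c$. The chart and the metric are real analytic if $c$ is.

\noindent
(2) The Weyl and Cotton tensors vanish to infinite order at $x$.
\end{thm*}

\begin{cor*}
Let $(M,c)$ be connected and real analytic, of dimension $n\geq3$.

\noindent
(1) If $c$ is not locally conformally flat, then every conformal map is
analytically linearisable around each fixed point, and every conformal vector
field around each zero. The components of the fixed point set, or of the zero
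set, are submanifolds.

\noindent
(2) In all cases, such a map or field is analytically conjugate near that point
to its holonomy, acting on the M\"obius space $O(\V)/P$.
\end{cor*}

\begin{proof}
Part (1) is immediate. In the non--flat case, Proposition \ref{2.2} conjugates $f$
to $\Ad(b)$, which is the action of $b$ on $O(\V)/P$ in the chart
$Z\mapsto\exp(Z)P$. In the flat case, (2) follows from Liouville's theorem.
\end{proof}

In particular, the conical singularities which zero sets can have according to
\cite{De} do not occur on connected analytic manifolds that are not conformally
flat.

\subsection{The full isotropy group}\label{2.5}
For larger groups, $\fu\cT_x$ is a sum of several images, and Proposition
\ref{2.3} controls only one of these at a time. In low signature this is enough.

\begin{thm*}
Suppose that $\min(p,q)\leq1$ and that $c$ is not infinitely flat at $x$. Then the
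conclusion of Proposition \ref{2.2} holds for $\Gamma=\Conf_x$.
\end{thm*}

\begin{proof}
We have to find a vector $I$ which is killed by $\fu$ and has $h(I,X)\neq0$. We may
assume $\fu\neq0$. Choose a null vector $Y$ with $h(X,Y)=1$, and put
$V=\{X,Y\}^\perp$. Each $N\in\fu$ is skew and kills $X$, so it has the form
$$
NY=\gamma,\qquad Nz=N_0z-h(\gamma,z)X\quad(z\in V),
$$
with $\gamma\in V$ and $N_0\in\so(V)$ nilpotent. By Proposition \ref{2.3}, $X$ is
not in the image of $N$. So $\gamma$ is orthogonal to $\ker N_0$, which means that
$\gamma\in N_0V$. In particular $N\mapsto N_0$ is injective, and its image is a
nonzero Lie algebra $\fu_0$ of nilpotent maps.

By Engel's theorem, $\fu_0V$ contains a vector $l\neq0$ killed by $\fu_0$. This
vector is orthogonal to $\fu_0V$ and hence null, so $V$ is Lorentzian. Choose a
null vector $l'\in V$ with $h(l,l')=1$, and let $V'\subset V$ be the orthogonal
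complement of $l$ and $l'$. It is definite, so it has no nonzero nilpotent skew
endomorphisms. Thus each $N_0$ is given by a vector $v\in V'$ via
$$
N_0z=h(l,z)v-h(v,z)l .
$$
The vector $\gamma$ depends linearly on $v$ and lies in the span of $v$ and $l$. A
linear map for which every vector is an eigenvector is a scalar. Hence there are
$a\in\R$ and $\beta\in V'$ such that $\gamma=av+h(\beta,v)l$ for all $N\in\fu$. For
$z=\beta-al'$ we get $N_0z=-\gamma$, and therefore
$N(Y+z)=h(N_0z,z)X=0$. So $I=Y+z$ is as required.
\end{proof}

\section{Sharpness, and an application to invariant theory}\label{3}

\subsection{Smooth structures}\label{3.1}
Let $S$ be the projectivised null cone of $\V=\R^{p+1,q+1}$. Each $A\in\so(\V)$
induces a vector field $\xi_A$ on $S$. Our examples are obtained by deforming the
conformal structure of $S$ while keeping some of these fields conformal. The
following criterion concerns only the vector fields, so it is not affected by
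such deformations.

\begin{lem*}
Let $X\in\V$ be a nonzero null vector, and let $A_1,\dots,A_r\in\so(\V)$ satisfy
$A_iX=0$ and $X\in\sum_iA_i(X^\perp)$. Then there is no smooth chart centred at
$[X]\in S$ in which all $\xi_{A_i}$ are linear.
\end{lem*}

\begin{proof}
The linear part of $\xi_{A_i}$ is the skew map induced by $A_i$ on $X^\perp/\R X$,
so it is trace free. A linearising chart would therefore give an invariant nowhere
vanishing density. This is a nowhere vanishing function $\psi$ on the null cone
near $X$, homogeneous of degree $-n$ and killed by all $A_i$. Differentiating
$A_i\psi=0$ at $X$ shows that $d\psi_X$ vanishes on $A_i(X^\perp)$. Hence
$-n\psi(X)=d\psi_X(X)=0$, a contradiction.
\end{proof}

\begin{prop*}
For all $p,q\geq1$ with $p+q\geq3$, there is a smooth conformal manifold of
signature $(p,q)$ which is not conformally flat on any nonempty open set, but has
a conformal vector field with a non--linearisable zero.
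\end{prop*}

\begin{proof}
Write $\V=\V_1\oplus\R^{1,1}$, with null coordinates $a,b$ on the second summand.
Choose a null vector $X\neq0$ in $\V_1$ and a vector $e\in\V_1\cap X^\perp$ not in
$\R X$. Let $A$ act on $\V_1$ by the nilpotent map
$z\mapsto\langle X,z\rangle e-\langle e,z\rangle X$, and on $\R^{1,1}$ by
$(a,b)\mapsto(a,-b)$. By the lemma, $\xi=\xi_A$ is not linearisable at $x=[X]$.

On the dense open set $S_0=\{ab\neq0\}$, the function $\tau=\frac12\log|a/b|$
satisfies $\xi\tau=1$. So the flow identifies $S_0$ with $\R\times\Sigma$, where
$\Sigma=\tau^{-1}(0)$. Also, $|ab|^{1/2}$ is an invariant density of weight one on
$S_0$. As $\tau\to\pm\infty$, the orbits converge to the two null lines $x_\pm$ of
$\R^{1,1}$, uniformly on compact subsets $C\subset\Sigma$. Hence $\R\times C$ is
closed in $S'=S\setminus\{x_+,x_-\}$.

Let $\mathcal B$ be the Fr\'echet space of smooth $\xi$--invariant sections of
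$S^2T^*S'[2]$. Fix a relatively compact open neighbourhood $O$ of $x$ in $S'$, and
let $\mathcal B_0\subset\mathcal B$ consist of the sections which have signature
$(p,q)$ on $\overline O$. This set is open and contains the flat conformal metric.

Let $y\in O\cap S_0$. Trivialising by $|ab|^{1/2}$, we get a linear map from
$\mathcal B$ to the space of $3$--jets at $y$ of $\tau$--independent symmetric
tensors. It is onto, because a tensor supported in $\R\times C$ extends smoothly
by zero to $S'$. The Weyl and Cotton tensors at $y$ are rational functions of such
a jet. They do not both vanish identically, as one sees from products
$d\tau^2+g'$ with $g'$ of non--constant curvature. So the elements of
$\mathcal B_0$ with $\Omega(y)\neq0$ form an open dense subset. By Baire's theorem,
some element has $\Omega(y)\neq0$ for all $y$ in a countable dense subset of $O$.
It defines the required structure on $O$.
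\end{proof}

\subsection{A family of representations of $\Ga^2$}\label{3.2}
Let $d\geq2$, and let $F_d$ be the space of one--forms on $\C^2$ spanned by
$$
v=z_1\,dz_2\qquad\text{and}\qquad w_{ij}=d(z_1^iz_2^j),\quad 1\leq i+j\leq d .
$$
It has dimension $\binom{d+2}2$ and is invariant under the affine group. The group
$U=\Ga^2$ of translations acts with generators
\begin{equation}\label{gens}
N_1v=w_{01},\quad N_2v=0,\quad N_1w_{ij}=i\,w_{i-1,j},\quad
N_2w_{ij}=j\,w_{i,j-1},
\end{equation}
where $w_{00}=0$. Put $E_d=F_d^*$, and define a $U$--fixed vector $X\in E_d$ by
$d\alpha=X(\alpha)\,dz_1\wedge dz_2$. The translation invariant elements of $F_d$
are the constant forms, which are closed. Thus
\begin{equation}\label{noslice}
X\text{ vanishes on }(F_d)^U,\qquad\text{or equivalently}\qquad
X\in N_1E_d+N_2E_d .
\end{equation}
On the other hand, any single translation preserves a form in $F_d$ which is not
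closed. So $X$ is not in the image of any one element of the Lie algebra of $U$.
This is the situation which Proposition \ref{2.3} does not cover.

To find invariants, we pass to homogeneous vector bundles, in the spirit of the
transfer principle \cite{Gro}. Let $G=SL(3,\C)$, and let $B\cong\mathbb P^2$ be the
space of lines $\ell$ in the projective plane. We write $\ell$ also for a defining
linear form, so that $\C\ell$ is the fibre of $\cO(-1)$. The complement of $\ell$
is an affine plane, so it has its own space $F_d$. These spaces form a homogeneous
bundle over $B$.

Polynomials of degree $\leq d$ on the complement of $\ell$ are quotients
$\phi/\ell^d$, where $\phi$ lies in the space $\W$ of ternary forms of degree $d$.
So they form the bundle $\W\otimes\cO(d)$, in which the constants are a trivial
subbundle. The constant two--forms are the multiples of a fixed homogeneous
two--form divided by $\ell^3$, so they form the bundle $\cO(3)$. Let $\cF$ be the
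bundle of the spaces $F_d$, tensored with $\cO(-3)$. We obtain $G$--equivariant
exact sequences
\begin{equation}\label{seq}
\begin{gathered}
0\to\cV\to\cF\xrightarrow{\ X\ }\cO\to0,\\
0\to\cO(-3)\to\W\otimes\cO(d-3)\to\cV\to0,
\end{gathered}
\end{equation}
where $\cV$ corresponds to the exact forms. The subgroup $U\subset G$ fixes the line
at infinity $\ell_0$ and acts trivially on the fibres of all $\cO(j)$ at $\ell_0$.
So the fibre of $\cF(j)$ at $\ell_0$ is $F_d$ as a representation of $U$.

\subsection{Hilbert's fourteenth problem}\label{3.3}
The polynomial functions on $E_d$ form the algebra $\bigoplus_kS^kF_d$. The
derivative $\partial_X$ in the direction $X$ acts on this algebra and commutes with
$U$. It plays the role of $\iota_X$, and we construct a nonzero sequence of
invariants which satisfies the analogue of \eqref{euler}.

\begin{thm*}
The ring of invariants of the ten--dimensional representation $E_3$ of $\Ga^2$ is
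not finitely generated. More precisely, every homogeneous system of generators
contains an element of each degree $k\geq1$.
\end{thm*}

\begin{proof}
For $d=3$ and $k\geq1$, the sequences \eqref{seq} give exact sequences
\begin{gather*}
0\to S^k\cV\to S^k\cF\xrightarrow{\ \partial_X\ }S^{k-1}\cF\to0,\\
0\to S^{k-1}\W\otimes\cO(-3)\to S^k\W\otimes\cO\to S^k\cV\to0 .
\end{gather*}
We tensor both with $\cO(1)$. Since $H^1(B,\cO(1))=0$ and $H^2(B,\cO(-2))=0$, the
second gives $H^1(B,(S^k\cV)(1))=0$. The first then shows that
$$
\partial_X:H^0(B,(S^k\cF)(1))\to H^0(B,(S^{k-1}\cF)(1))
$$
is onto. By complete reducibility, this map has a $G$--equivariant right inverse.
Starting from $H^0(B,\cO(1))=\C^3$, we apply these right inverses successively and
evaluate at $\ell_0$. This gives $U$--equivariant linear maps
$$
j_k:\C^3\to S^kF_3\qquad\text{with}\qquad \partial_Xj_{k+1}=j_k,\quad j_0\neq0 .
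$$

Choose $e\in\C^3$ with $j_0(e)=1$. The form $\alpha=j_1(e)$ has $X(\alpha)=1$, so by
\eqref{noslice} we have $N_i\alpha\neq0$ for some $i$. All products of two of the
generators $N_1,N_2$ vanish on the standard representation $\C^3$, so $N_ie$ is
fixed by $U$. Thus $s_k=j_k(N_ie)$ is an invariant of degree $k$, and
$$
\partial_X^{k-1}s_k=s_1=N_i\alpha\neq0\qquad(k\geq1).
$$

Let $\fm$ be the ideal of the ring of invariants spanned by the invariants of
positive degree. By \eqref{noslice}, $\partial_X$ kills the invariants of degree
one. So it preserves $\fm$, and being a derivation it preserves $\fm^2$. Since
$s_1\notin\fm^2$, we get $s_k\notin\fm^2$ for all $k$. Hence $\fm/\fm^2$ is nonzero
in every positive degree.
\end{proof}

\subsection*{Remarks}
The action \eqref{gens} is defined over $\mathbb Q$, so the theorem holds over every
field of characteristic zero. Proving infinite generation by a sequence of
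invariants of growing degree in one variable, here $v$, is an idea of P.~Roberts
\cite{Ro}. The geometric mechanism, a nef line bundle which is not semiample, is
familiar from O.~Zariski's example \cite{Za}.

\subsection{Two commuting conformal fields}\label{3.4}
Up to constants, the $s_k$ are the Taylor coefficients at $X$ of a formal invariant
function of negative homogeneity. To deform a conformal structure we need a
convergent one, and for this we take $d=4$. We use H.~Grauert's criterion
\cite[\S3]{Gra}: a connected compact complex submanifold with negative normal
bundle can be contracted to a point by a proper holomorphic map, defined on a
neighbourhood and biholomorphic off the submanifold.

\begin{lem*}
There is a nonzero germ $s$ at $X$ of a holomorphic function on $E_4$ which is
homogeneous of degree $-2$ and killed by $N_1$ and $N_2$.
\end{lem*}

\begin{proof}
Consider the bundle of lines in $\cF^*$, and in it the section $\Sigma$ defined by
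$X$. By \eqref{seq}, the normal bundle of $\Sigma$ is
$\cV^*\subset\W^*\otimes\cO(-1)$, which is negative. So $\Sigma$ can be contracted
to a point. Let $\mathcal L$ be the line bundle whose local sections are the
functions on $\cF^*$ that are homogeneous of degree $-2$. Its direct image under
the contraction is coherent, and it is nonzero away from the image of $\Sigma$.
The support of a coherent sheaf is closed, so the stalk at that point is nonzero
too. Hence $\mathcal L$ has a nonzero section on some connected
$SU(3)$--invariant neighbourhood of $\Sigma$.

By the Peter--Weyl theorem, the sections on this neighbourhood contain a nonzero
finite dimensional $SU(3)$--invariant subspace $W$. This is a representation of
$\mathfrak{sl}(3,\C)$, so $N_1$ and $N_2$ act on it by commuting nilpotent maps.
Restriction to the fibre over $\ell_0$ maps $W$ to germs at $X$ of functions on
$E_4$, and it commutes with $N_1$ and $N_2$. It is nonzero, since $SU(3)$ is
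transitive on $B$. So its image contains a nonzero element killed by $N_1$ and
$N_2$.
\end{proof}

\begin{thm*}
For $p,q\geq14$ there is a real analytic metric of signature $(p,q)$ which is not
conformally flat, with two commuting conformal vector fields that vanish at a
point and are not simultaneously linearisable there.
\end{thm*}

\begin{proof}
Let $E$ be the real form of $E_4$ given by \eqref{gens}, which has dimension $15$.
Taking the real or the imaginary part, we may assume that the germ $s$ of the lemma
is real on $E$. Put $\V=E\oplus E^*\oplus\R^{p-14,q-14}$, with the natural split
inner product on $E\oplus E^*$. Then $N_1$ and $N_2$ act on $\V$ by commuting skew
maps, and $X\in E$ is null. Since $E\subset X^\perp$, Lemma \ref{3.1} and
\eqref{noslice} show that $\xi_{N_1}$ and $\xi_{N_2}$ are not simultaneously
linearisable at $[X]\in S$.

Denote the linear functions $w_{ij}$ on $E$ by $u^1,\dots,u^{14}$, with
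$u^1=w_{10}$ and $u^2=w_{01}$. The tensor $s\,(u^1du^2-u^2du^1)^2$, pulled back to
a neighbourhood of $X$ in $\V$, is killed by $N_1$ and $N_2$. It is homogeneous of
degree two, and the Euler field inserts trivially into it. Adding it to the flat
metric and restricting to the null cone therefore gives a conformal structure near
$[X]$ for which both fields are conformal. On the slice $v=1$ of the cone it is
represented by
$$
g=2\,du^i\,dp_i+g_0+b_{ij}(u)\,du^idu^j,\qquad
b=s|_{v=1}\,(u^1du^2-u^2du^1)^2 .
$$
Here the $p_i$ are the coordinates on $E^*$ dual to the $u^i$, and $g_0$ is the flat
metric of $\R^{p-14,q-14}$. This metric is analytic of signature $(p,q)$.

The forms $du^i$ are parallel and span a totally null subbundle. So the only
nonzero curvature components are, up to an overall sign,
$$
R_{ijkl}=\tfrac12(\partial_j\partial_kb_{il}+\partial_i\partial_lb_{jk}
-\partial_i\partial_kb_{jl}-\partial_j\partial_lb_{ik}).
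$$
Thus $g$ is Ricci flat and $R$ is its Weyl tensor. Using $u^ib_{ij}=0$ and writing
$\theta=u^i\partial_i$, one computes
$u^iu^kR_{ijkl}=-\frac12\theta(\theta+1)b_{jl}$. Since $b$ is analytic, vanishes at
the origin and is not identically zero, $R$ is not identically zero.
\end{proof}

\subsection*{Remarks}
By Theorem \ref{2.4}, every linear combination of the two fields is linearisable on
its own. We have not decided whether Theorem \ref{2.5} extends to
$2\leq\min(p,q)\leq13$. We also leave open whether a non--linearisable conformal
vector field of a structure which is only smooth must be smoothly conjugate to its
holonomy.

\end{document}
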